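# Vizing's Theorem in Deterministic Near-Linear Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that $(\Delta+1)$-edge-colors a simple graph with $n$ vertices, $m$ edges and maximum degree $\Delta$ in $O(m\log^2\Delta\,\log n)$ time. Near-linear time was previously known only with randomization, and the best deterministic bound was $m\cdot 2^{O(\sqrt{\log\Delta})}\log n$. Our algorithm measures progress by a vertex cover of the uncolored edges. It never flips a long alternating path completely. Instead it cuts many such paths at a small set of vertices, which becomes the next cover.

## 1. Introduction

Vizing [12] proved that every simple graph has a proper edge coloring with $\Delta+1$ colors. The main bounds for computing one are as follows.

| Source | Time | Type |
|---|---|---|
| Vizing [12] | $O(mn)$ | deterministic |
| Arjomandi [2]; Gabow et al. [9]; Sinnamon [11] | $\tilde O(m\sqrt n)$ | deterministic |
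| Assadi, Behnezhad, Bhattacharya, Costa, Solomon, Zhang [3] | $O(m\log\Delta)$ w.h.p. | randomized |
| The same authors [4] | $m\cdot2^{O(\sqrt{\log\Delta})}\log n$ | deterministic |
| **This paper** | $O(m\log^2\Delta\,\log n)$ | **deterministic** |

For bipartite graphs, deterministic $O(m\log\Delta)$ time is classical [7]. For general graphs, [4] is to our knowledge the best previous deterministic bound; see also the recent account in [10].

**Theorem 1.** *There is a deterministic algorithm that, given a simple graph with $n$ vertices, $m$ edges and maximum degree $\Delta\ge2$, computes a $(\Delta+1)$-edge coloring in $O(m\log^2\Delta\,\log n)$ worst-case time.*

This removes the randomness from the main theorem of [3] at a polylogarithmic cost, and it replaces the factor $2^{O(\sqrt{\log\Delta})}$ of [4] by $\log^2\Delta$. We do not improve the randomized bound.

The model is the word RAM with $O(\log n)$-bit words. We use one table indexed by (vertex, color) pairs, which needs no initialization [1, Exercise 2.12]. Replacing it by a balanced search tree at each vertex gives $O(m)$ space and $O(m\log^3\Delta\,\log n)$ time.

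As an application, Chuzhoy, Khanna and Song [6] remark that their $n^{1/2+o(1)}$ amortized update time for dynamic maximal matching becomes $\tilde O(\sqrt n)$ if the randomized algorithm of [3] replaces that of [4]. Theorem 1 supplies a deterministic near-linear routine for this replacement.

### The idea

Suppose the graph is $\Delta$-regular and the uncolored edges form $s$ stars with $k$ edges each. Each center misses at least $k$ colors. We can therefore hope to find disjoint color pairs that serve a $k/\Delta$ fraction of the uncolored edges. The alternating paths of such a batch are edge-disjoint.

Follow each path for only $O(\ell)$ steps. If the path ends, color its uncolored edge as usual. Half of the remaining paths can be hit by $O(n/\ell)$ vertices, however many paths there are. Slide their uncolored edges to these vertices, and set the vertices aside as new centers.

After $O(\Delta/k)$ batches, a constant fraction of the uncolored edges has left the old centers. With $\ell=Km/(sk)$, following the paths takes $O(Km)$ time and creates $O(s/K)$ new centers. Taking $K=\Theta(\log\Delta)$ and repeating $O(\log\Delta)$ times clears most of the old centers and halves the number of centers overall.

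### What is borrowed and what is new

Several ingredients come from earlier work.

- Arranging the uncolored edges in stars is due to Bhattacharya, Carmon, Costa, Solomon and Zhang [5].
- Giliberti, Hajiaghayi and Yun [10] delete $\tilde O(n/\Delta)$ vertices before each Euler split, in a parallel algorithm. Lemma 5 is a weighted variant of their recursion.
- Our forks and pairs are versions of the u-fans of [9].
- Reserving missing colors, resolving intersecting fans, and sliding uncolored edges along paths follow [3, 9].
- Disjoint color pairs and bit-by-bit color exchanges are used in [8, 10].

The new part is the cover-halving procedure (Lemmas 3 and 4), including the construction of batches in the presence of odd cycles. The proof is self-contained.

## 2. Preliminaries

Logarithms are base 2. Graphs are simple and are given as edge lists, so isolated vertices are ignored. The palette is $\{0,\dots,q-1\}$, where $q\ge2$ exceeds the maximum degree.

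A *coloring* is a proper partial edge coloring. Its uncolored edges are *blanks*. It is *complete* if it has no blanks.

If no edge at $v$ has color $c$, then $v$ *misses* $c$, and $(v,c)$ is a *hole*. An operation *fills* this hole if afterwards $c$ appears at $v$.

For colors $a\ne b$, the spanning subgraph of edges colored $a$ or $b$ consists of even cycles and paths, called *$ab$-components*. A vertex missing both colors is a path with no edges. Each path component contains exactly two holes with colors in $\{a,b\}$, its *end holes*. *Flipping* the component exchanges $a$ and $b$ on it. This keeps the coloring proper and affects no holes except the end holes.

The *volume* of a vertex set is $\operatorname{vol}_G(X)=\sum_{v\in X}\deg_G(v)$.

**Lemma 2 (hitting).** *Let $G$ have $m$ edges. Given $N$ vertex sets of size $\ell$, one can find in $O(N\ell)$ time a set $Y$ that meets at least $N/2$ of them and has $\operatorname{vol}_G(Y)\le4m/\ell$.*

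*Proof.* Let $\tau=N\ell/(4m)$. Scan the vertices that occur in the sets. Add $v$ to $Y$ if it lies in at least $\tau\deg_G(v)$ sets not yet hit. Then $\operatorname{vol}_G(Y)\le N/\tau=4m/\ell$.

At the end, each vertex $v$ lies in at most $\tau\deg_G(v)$ unhit sets. So the unhit sets have total size at most $2m\tau=N\ell/2$. ∎

## 3. The main lemma and the proof of Theorem 1

Sections 4–7 prove the following.

**Lemma 3 (main lemma).** *Let $G$ have $m$ edges and maximum degree less than $q$. Let $H\subseteq G$, let $k,\ell\ge1$ be integers, and let $S\subseteq V(H)$ satisfy*
$$\operatorname{vol}_G(S)\le W,\qquad \deg_H(x)\le q-k\quad\text{for all }x\in S.$$
*Suppose we are given a coloring of $H$ with $\lambda\ge1$ blanks, all incident to $S$. In deterministic time $O(m\log q+qW+\lambda\ell)$ one can compute*

- *a set $X$ with $\operatorname{vol}_G(X)=O\big(qm/(k\ell)\big)$, and*
- *a coloring of $H-X$ with at most $(1-\frac1{192})\lambda$ blanks, all incident to $S$.*

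**Lemma 4 (halving the cover).** *Let $G$ have $m$ edges and maximum degree less than $q$. Suppose we are given a set $U$ with $\operatorname{vol}_G(U)\le W$ and a complete coloring of $G-U$. In time $O(m\log^2q+qW\log q)$ one can compute a set $U'$ with $\operatorname{vol}_G(U')\le W/2$ and a complete coloring of $G-U'$.*

*Proof.* We maintain a set $Z$, initially empty, and a coloring of $G-Z$ whose blanks are all incident to $U$. Let $\lambda$ be the current number of blanks. Initially $\lambda\le W$. While $\lambda>W/(4q)$, do the following.

Assign each blank to an endpoint in $U$, and let $u_x$ be the number assigned to $x$. Put
$$\rho=\frac{\lambda}{2W},\qquad S=\{x\in U\setminus Z:\ u_x\ge\rho\deg_G(x)\}.$$
At most $\rho W=\lambda/2$ blanks are assigned outside $S$.

Form $H$ from $G-Z$ by keeping $\lceil u_x/2\rceil$ of the blanks assigned to each $x\in S$ and temporarily removing all other blanks. Then $H$ has at least $\lambda/4$ blanks. For $x\in S$, since $q-\deg_G(x)\ge1$,
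$$q-\deg_H(x)\ \ge\ q-\deg_G(x)+\lfloor u_x/2\rfloor\ \ge\ \frac{q-\deg_G(x)+u_x}{2}\ \ge\ \frac{\rho q}{2}.$$

Apply Lemma 3 with $k=\lceil\rho q/2\rceil$ and $\ell=\lceil Cm(\log q)/\lambda\rceil$, where $C$ is a constant. Add the resulting set $X$ to $Z$, and put back the removed blanks that avoid $X$. This takes $O(m\log q+qW)$ time and multiplies $\lambda$ by at most $1-1/768$. It increases $\operatorname{vol}_G(Z)$ by
$$O\!\left(\frac{qm}{k\ell}\right)=O\!\left(\frac{\lambda}{\rho\,C\log q}\right)=O\!\left(\frac{W}{C\log q}\right).$$

The loop ends after $O(\log q)$ iterations, a bound independent of $C$. For large enough $C$ we therefore have $\operatorname{vol}_G(Z)\le W/4$. Let $U'$ consist of $Z$ and one endpoint of each remaining blank. Its volume is at most $W/4+q\cdot W/(4q)=W/2$. ∎

**Lemma 5 (a small initial cover).** *Let $G$ have $m$ edges and maximum degree at most $D$, where $D\ge1$. Put $w(D)=5\log(D+1)/D$. In $O(m\log^3(D+1))$ time one can compute a set $U$ with $\operatorname{vol}_G(U)\le w(D)m$ and a complete $(D+1)$-coloring of $G-U$.*

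*Proof.* If $m=0$ there is nothing to do. If $D\le7$, then $w(D)>2$ and we take $U=V(G)$. Let $D\ge8$.

*Lowering the degree.* Suppose a subgraph of $G$ has maximum degree at most $d\in\{D,D-1,D-2\}$. It has at most $2m/d$ vertices of degree $d$. Apply Lemma 2 to their neighborhoods $\lceil\log d\rceil$ times, each time to those not yet hit. Delete the hitting sets. Also delete the at most $2m/d^2$ vertices whose neighborhoods remain unhit. The maximum degree is now at most $d-1$.

Doing this for $d=D,D-1,D-2$ takes $O(m)$ time. It gives a set $Z$ with $\operatorname{vol}_G(Z)=O(w(D)m)$ such that $G-Z$ has maximum degree at most $D-3$.

*Splitting.* Partition the edges of $G-Z$ into $G_1$ and $G_2$ so that the two degrees of each vertex differ by at most 2. To do so in linear time, join the odd-degree vertices to a new vertex and alternate along Euler tours, starting at the new vertex in its component.

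Both parts have maximum degree at most $D'=\lfloor(D-1)/2\rfloor$. Since $2(D'+1)\le D+1$, we can recurse on them with disjoint palettes, obtaining $U_1$ and $U_2$. This gives a complete coloring of $G-U_0$, where $U_0=Z\cup U_1\cup U_2$.

*Shrinking.* A non-isolated vertex $v$ of $G_i$ has $\deg_{G-Z}(v)\le2\deg_{G_i}(v)+2\le4\deg_{G_i}(v)$. Also $D'\ge D/3$, so $w(D')\le3w(D)$. Hence
$$\operatorname{vol}_G(U_0)\le2\operatorname{vol}_G(Z)+4\operatorname{vol}_{G_1}(U_1)+4\operatorname{vol}_{G_2}(U_2)=O(w(D)m).$$
A constant number of applications of Lemma 4 with $q=D+1$ bring the volume down to $w(D)m$. They take $O(m\log^2D)$ time, because $qW=O(m\log D)$.

The recursion has depth $O(\log D)$, and the graphs at each depth are edge-disjoint. ∎

**Proof of Theorem 1.** Apply Lemma 5 with $D=\Delta$. Then apply Lemma 4 with $q=\Delta+1$ until the volume is below 1, at which point every edge is colored. There are $O(\log n)$ applications. Each has $qW=O(m\log\Delta)$ and so takes $O(m\log^2\Delta)$ time. The total is
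$$O(m\log^3\Delta+m\log^2\Delta\,\log n)=O(m\log^2\Delta\,\log n).\qquad∎$$

## 4. Tools for the main lemma

From now on we work in the setting of Lemma 3. Note that $\lambda\le W$ and $k\le q$. The algorithm recolors edges of $H$ and deletes vertices, and $X$ is the set of all vertices it deletes. The symbol $\lambda$ always denotes the initial number of blanks.

Every blank has a designated endpoint in $S$, its *center*. Its other endpoint is its *leaf*. The number of blanks never increases. A decrease by one, through coloring or through vertex deletion, is an *elimination*. We need $\lambda/192$ eliminations.

### 4.1 Objects

We maintain five kinds of objects. Each *holds* certain holes, and a hole held by no object is *free*.

- A **fork** of color $c$ consists of two blanks $xv,xv'$ with the same center $x$. It holds $(v,c)$ and $(v',c)$.

- A **track** of *type* $\{\beta,c\}$ is a simple path $p_0p_1\dots p_{\ell+1}$. Its first edge is a blank with center $p_0$, and its other edges are colored $\beta,c,\beta,\dots$ in order. It holds $(p_0,\beta)$ and $(p_1,c)$.

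Each blank belongs to at most one fork or track. A blank belonging to neither is a **single**.

- A **fan** of a single $xv_1$ with center $x$ consists of distinct neighbors $v_1,\dots,v_r$ of $x$, its *leaves*, and colors $c_1,\dots,c_r$. The edge $xv_{i+1}$ has color $c_i$ for $i<r$. The fan holds all the holes $(v_i,c_i)$, and its edges are the $xv_i$.

- A **pair** of color $c$ consists of two singles $xv,x'v$ with the same leaf $v$. It holds $(v,c)$.

- A **list** $B_x$, for $x\in S$, is a set of at most $k$ colors. It holds $(x,\beta)$ for each $\beta\in B_x$.

We maintain three invariants.

- **(I1)** No hole is held by two objects.
- **(I2)** All tracks and fans are pairwise edge-disjoint, and no two fans share a leaf.
- **(I3)** Any two track types are equal or disjoint.

To *cancel* an object is to forget it and release its holes. This changes no colors. When an operation fills a hole held by another object, we cancel that object. The exception is a list, which just loses the color concerned.

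**Lemma 6 (free holes).** *Let $q_v=\deg_H(v)+k$ for $v\in S$, and $q_v=\deg_H(v)+1$ otherwise, so that $q_v\le q$.*

1. *If forks are the only objects, each $x\in S$ has at least $k$ free holes among the first $q_x$ colors.*
2. *Suppose $v$ is not a leaf of a fan, and either $v$ has no nonempty list or $v$ is the center of a single. Then $v$ has a free hole among the first $q_v$ colors.*

*Proof.* Count the colors that appear at $v$ or are held at $v$ by forks, tracks and pairs. Each edge at $v$ accounts for at most one such color, and a single with center $v$ accounts for none. A list holds at most $k$ further colors. Both claims follow. ∎

**Data structures.** The (vertex, color) table stores the edge of that color at that vertex, or the holder of that hole. Each vertex $v$ keeps a doubly linked list of its free holes among the first $q_v$ colors. Edges point to their tracks, fan leaves point to their fans, and centers keep lists of their blanks.

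Setting this up takes $O(m+qW)$ time. Afterwards each lookup or update takes constant time. Creating or cancelling an object takes time proportional to its size.

### 4.2 Moving a blank

To **rotate** a fan to $v_i$, give $xv_j$ the color $c_j$ for all $j<i$, and leave $xv_i$ blank. The set of colors at $x$ does not change. We regard $xv_i$ as the same blank as before, with the same center.

To **shift** a track to its edge $p_jp_{j+1}$, where $j\ge1$, give each earlier edge the color of its successor, and leave $p_jp_{j+1}$ blank. Afterwards $p_{j+1}$ misses the former color of $p_jp_{j+1}$. This hole is new and hence free.

After either operation the fan or track ceases to exist. Both operations keep the coloring proper. They recolor only the object's own edges and fill only its own holes. By (I1) and (I2), **rotations and shifts leave every other object intact**.

### 4.3 Launching a blank

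Let $xv$ be a blank with center $x$. Let $(x,\beta)$ and $(v,c)$ be holes, with $\beta\ne c$, that have just been released for its use. Assume that every track has type equal to or disjoint from $\{\beta,c\}$.

Let $P$ be the $\beta c$-component of $v$, which is a path starting at $v$. Call $P$ *short* if it has at most $2\ell$ edges. The blank is *blocked* if $P$ is short and contains $x$. We **launch** an unblocked blank as follows.

- If $P$ is short, flip it and color $xv$ with $\beta$. This is an elimination.
- Otherwise, make a track from $xv$ and the first $\ell$ edges of $P$.

Testing for blocking and launching both take $O(\ell)$ time.

**Lemma 7.** *Let $h$ be the end hole of $P$ other than $(v,c)$.*

1. *If $P$ is short, the launch fills no holes other than $(x,\beta)$, $(v,c)$ and $h$. Any track with an edge on $P$ holds $h$ and is cancelled.*
2. *Otherwise, the new track is edge-disjoint from all other tracks, and none of its vertices $p_1,\dots,p_{\ell+1}$ misses $\beta$. In particular, none of them is $x$.*

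*Proof.* An existing track with an edge on $P$ has type $\{\beta,c\}$. Its colored part is therefore a subpath of $P$ that starts at an end hole held by the track. This hole is not $(v,c)$. So it is $h$, and the colored part consists of the last $\ell$ edges of $P$. If $P$ is short, flipping it fills $h$ and so cancels the track. The first sentence of part 1 holds because a flip affects only end holes.

If $P$ has more than $2\ell$ edges, its first $\ell$ edges are disjoint from its last $\ell$ edges. Moreover, each of its first $\ell+1$ vertices has an edge of color $\beta$. This gives part 2. ∎

### 4.4 Flushing the tracks

Suppose the only objects are forks and $T$ tracks. To **flush**, apply Lemma 2 to the sets $\{p_2,\dots,p_{\ell+1}\}$ of the tracks, obtaining a set $Y$. Shift each track that is hit to an edge incident to $Y$, and cancel the other tracks. Then delete $Y$, and cancel every fork that loses a blank.

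**Lemma 8.** *A flush causes at least $T/2$ eliminations and cancels at most one fork per elimination. It deletes volume at most $4m/\ell$. Apart from removing the deleted edges, it takes $O(T\ell)$ time.*

*Proof.* The shifts do not disturb one another. The blank of each shifted track is deleted, and all surviving blanks keep their centers. The bounds follow from Lemma 2. ∎

Removing deleted edges costs $O(m)$ over the whole algorithm. To obtain the volume bound of Lemma 3, it suffices to use $O(q/k)$ flushes.

## 5. Stage 1: making forks

**Lemma 9.** *In $O(m+qW+\lambda\ell)$ time and with $O(q/k)$ flushes, one can obtain either $\lambda/16$ eliminations or $\lambda/8$ forks.*

An *event* is an elimination or the creation of a fork. Define
$$\Psi=2\cdot(\text{number of eliminations so far})+(\text{current number of forks}).$$
In this stage, forks are cancelled only by eliminations, and each elimination cancels at most one. So each event increases $\Psi$ by at least 1. Since $\Psi\le2\lambda$, there are at most $2\lambda$ events in total.

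Initially every blank is a single. We run *rounds* while $\Psi<\lambda/4$. Once $\Psi\ge\lambda/4$, one of the two outcomes in Lemma 9 holds.

At the start of a round, forks are the only objects, and there are at least $\lambda-2\Psi\ge\lambda/2$ singles. The round proceeds as follows.

1. For each center $x$ of a single, form a list $B_x$ from $k$ free holes (Lemma 6(1)).
2. For $\beta=0,\dots,q-1$, perform *step $\beta$*. It has three parts, described below: growing, selecting and launching.
3. Discard the lists and flush.

During the round, we empty $B_x$ whenever $x$ is no longer the center of any single. Thus Lemma 6(2) applies to every vertex that is not a leaf of a fan.

In step $\beta$, a vertex $x$ is *active* while $\beta\in B_x$. Lists only shrink, so an active vertex has missed $\beta$ since the round began.

### 5.1 Growing

The active vertices take turns. In its turn, $x$ processes one by one the singles with center $x$ that were present when the turn began, for as long as $x$ stays active.

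To process a single $xv_1$, we grow a fan $F$. Start with $i=1$ and apply the following rules in order.

- **(G1)** If $v_i$ misses $\beta$, rotate $F$ to $v_i$ and color $xv_i$ with $\beta$. Stop.

- **(G2)** If $v_i$ is a leaf of another fan $F'$, let $c_i$ be the color that $F'$ holds at $v_i$. Rotate $F'$ to $v_i$, and call its blank the *partner* of $F$. Otherwise, choose any free hole $(v_i,c_i)$. In both cases $F$ now holds $(v_i,c_i)$.

- **(G3)** If $x$ misses $c_i$, rotate $F$ to $v_i$ and color $xv_i$ with $c_i$. Stop.

- **(G4)** If another fan with center $x$ holds a hole $(v',c_i)$, rotate that fan to $v'$ and rotate $F$ to $v_i$. Make $xv_i,xv'$ a fork of color $c_i$. Stop.

- **(G5)** If $F$ has a partner, keep $F$ as a *linked* fan and stop. Otherwise, if $c_i\in\{c_1,\dots,c_{i-1}\}$, keep $F$ as a *closed* fan and stop.

- **(G6)** Let $xv_{i+1}$ be the edge of color $c_i$ at $x$. If it lies on no track, increase $i$ and return to (G1). If it is the edge $p_jp_{j+1}$ of a track, shift the track to this edge, and give the resulting blank the center $x$. Rotate $F$ to $v_i$. Now $p_{j+1}$ misses $c_i$, and there are two cases.
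  - If $p_{j+1}=x$, color $xv_i$ with $c_i$. Stop.
  - If $p_{j+1}=v_{i+1}$, make $xv_i,xv_{i+1}$ a fork of color $c_i$. Stop.

At the end of the turn, rotate each linked fan to its last leaf $v_r$. Its blank and its partner become a pair of color $c_r$.

A *gadget* is a closed fan, a pair, or (temporarily) a linked fan together with its partner. The *color* of a fan gadget is its last color $c_r$. The *centers* of a gadget are the centers of its one or two blanks. Whenever a vertex becomes inactive, we cancel all gadgets that have it as a center.

**Lemma 10.** *Growing is well defined and preserves (I1)–(I3). Each event cancels at most one fork and ends at most one track. When growing finishes, no gadget has color $\beta$, and gadgets of the same color have no common center.*

*Proof.* By (G1), an active vertex is never a leaf of a kept fan, and no $c_i$ equals $\beta$.

We claim that when $F$ reaches $v_i$, the edge $xv_i$ lies in no track and no other fan.

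- It lies in no track. For $i=1$ it is a single, and for $i>1$ this was checked in (G6).
- It lies in no fan with center $v_i$, since the active vertex $x$ would be a leaf of that fan.
- It lies in no other fan with center $x$. For $i=1$, this is because the only blank of a fan is its own. For $i>1$, that fan would hold a hole of color $c_{i-1}$, and (G4) would have stopped $F$.

Similarly, (G5) ensures that the leaves of $F$ are distinct.

It follows that the fan $F'$ in (G2) has a center other than $x$, and so it is closed. It disappears before $F$ takes the hole at $v_i$, so fans keep disjoint leaf sets. If there is no such $F'$, a free hole exists by Lemma 6(2). New forks and pairs take only holes that have just been released or created. Hence the invariants are preserved.

Only two rules can fill a hole held by an uninvolved object. Rule (G1) fills $(x,\beta)$, which is held by a list, and $(v_i,\beta)$. Rule (G3) fills $(x,c_i)$. Rule (G6) ends only the track that it shifts. This proves the claim about events.

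Finally, consider the fans with center $x$ that are present just before the linked ones are converted into pairs. By (G4), their color sets are pairwise disjoint. Each surviving gadget with center $x$ contains the blank of a different one of these fans. The gadget's color is one of that fan's colors; for a partner, this follows from the choice of $c_i$ in (G2). So the gadgets with center $x$ have distinct colors. ∎

### 5.2 Selecting

Let $n_c$ be the number of gadgets of color $c$. Let $t_c$ be the number of tracks whose type contains $c$. Call $c$ *eligible* if
$$n_c>0\qquad\text{and}\qquad n_c\ge2(t_\beta+t_c).$$
If no color is eligible, cancel all gadgets and end the step.

Otherwise choose an eligible $c$ with the largest $n_c$. The gadgets of color $c$ are *selected*, and all other gadgets are cancelled. Also cancel all tracks whose type contains $\beta$ or $c$; we call these tracks *evicted*. There are at most $n_c/2$ of them.

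### 5.3 Launching

Go through the selected gadgets, skipping any that have been cancelled in the meantime. From each, we launch one blank with the colors $\beta$ and $c$, taking the hole $(x,\beta)$ from the list of its center $x$. An unblocked blank can always be obtained, as follows.

*A pair $xv,x'v$.* The $\beta c$-component of $v$ cannot contain all three holes $(v,c)$, $(x,\beta)$ and $(x',\beta)$. So one of the two blanks is unblocked. Cancel the pair and launch that blank.

*A closed fan with $c=c_r=c_j$, where $j<r$.* The colors $c_1,\dots,c_{r-1}$ are distinct and differ from $\beta$. Let $P$ be the $\beta c$-component of $v_j$.

- If $P$ is not short or avoids $x$, rotate the fan to $v_j$. This changes no edge of color $\beta$ or $c$, so $xv_j$ is unblocked.
- Otherwise the end holes of $P$ are $(v_j,c)$ and $(x,\beta)$. So $P$ contains $v_{j+1}$ but not $v_r$. Rotate the fan to $v_r$. In the $\beta c$-subgraph, this only replaces $xv_{j+1}$ by $xv_j$. The component of $v_r$ is unchanged and avoids $x$, so $xv_r$ is unblocked.

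We check the effect of a launch on the remaining selected fans. Every edge of such a fan is incident to its center $y$, and $y$ misses $\beta$. By Lemma 7(2), a new track contains no such edge. If a flipped path contains such an edge, then $(y,\beta)$ is the hole $h$ of Lemma 7. In that case $y$ becomes inactive and its gadget is cancelled. So all remaining objects stay valid and the invariants hold.

Selected gadgets have no common center. Hence **each elimination in this part cancels at most one other gadget, fork or track**. No gadgets remain at the end of the step.

### 5.4 Progress in a round

**Lemma 11.** *Every round, including its flush, has at least $k\lambda/(196q)$ events.*

*Proof.* For the round, define:

- $E$, the number of events before the flush;
- $A$, the total number of selected gadgets;
- $T$, the number of tracks present at the flush;
- $N_\beta$, the number of gadgets when growing finishes in step $\beta$.

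*Selected gadgets give progress.* Let $T^*\le A$ be the number of tracks created in the round. Each selected gadget causes an elimination, is cancelled by one, or creates a track. So $A\le2E+T^*$. Each track survives to the flush, is ended by an event, or is evicted. So $T^*\le T+E+A/2$. Together these give
$$A\le6E+2T.\tag{1}$$

*Many gadgets are selected.* Let $a_\beta$ be the number of gadgets selected in step $\beta$. At the moment of selection, every color $c$, eligible or not, satisfies
$$n_c\le a_\beta+2(t_\beta+t_c).$$
Summing over $c$ and using $\sum_ct_c\le2A$ gives $N_\beta\le qa_\beta+2qt_\beta+4A$.

A track counted by $t_\beta$ in step $\beta$ was created in an earlier step whose selected color was $\beta$. So each track is counted in this way at most once in the round. Summing over $\beta$,
$$\sum_\beta N_\beta\le qA+2qA+4qA=7qA.\tag{2}$$

*There are many gadgets or many events.* A *ticket* $(e,\beta)$ consists of a single $e$ present at the start of the round and a color $\beta$ in the initial list of its center. There are at least $k\lambda/2$ tickets.

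A ticket *succeeds* if $e$ belongs to a gadget when growing finishes in step $\beta$. At most $2\sum_\beta N_\beta$ tickets succeed. If a ticket fails, then one of the following happened before that moment.

(a) The blank $e$ was colored, or entered a fork or a track. This happens to at most $2E+A$ blanks, each of which has at most $k\le q$ tickets.

(b) The hole of color $\beta$ at the center of $e$ was filled. An event fills at most two holes held by lists, and each such hole concerns at most $q$ tickets. This accounts for at most $2qE$ tickets.

(c) Neither (a) nor (b) happened. Then the center of $e$ stayed active. So $e$ was processed in step $\beta$, entered a gadget by (G5), and later ceased to belong to any gadget. This requires an event, and one event can cause it in only three ways:

- It fills a hole held by the gadget. This affects at most 2 tickets.
- It makes the gadget's other center inactive. This affects at most $2q$ tickets.
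- It uses, in (G3) or (G4), a fan whose partner is $e$. This affects at most 2 tickets.

Since $q\ge2$, the number of failed tickets is at most
$$q(2E+A)+2qE+(2q+4)E\le q(8E+A).$$
By (2) and (1),
$$\frac{k\lambda}{2}\le14qA+q(8E+A)\le q(98E+30T)\le98q\,(E+T/2).$$
By Lemma 8, the round has at least $E+T/2$ events. ∎

### 5.5 Proof of Lemma 9

By Lemma 11 there are $O(q/k)$ rounds, and hence $O(q/k)$ flushes. It remains to bound the time.

During the turn of $x$, an array indexed by colors records the colors of the fans with center $x$. With it, every test in (G1)–(G6) takes constant time.

Between consecutive events in the turn, all fans grown at $x$ are kept, and they are edge-disjoint. A turn therefore costs $O(\deg_H(x))$, plus $O(q)$ per event. We charge the cost of rotating or cancelling an object, and of grouping gadgets by color, to their creation.

Each vertex has at most $k$ turns per round. So, apart from the $O(q)$ per event, forming the lists, growing and selecting cost $O(kW+q)$ per round. Every round has an event, so the $O(q)$ term can be charged to events as well.

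Launching costs $O(\ell)$ per selected gadget, and flushing costs $O(\ell)$ per track. By (1) and Lemma 8, this is $O(\ell)$ per event, amortized over the round.

There are at most $2\lambda$ events, and $\lambda\le W$. The total time is
$$O\!\left(m+\frac qk\cdot kW+\lambda(q+\ell)\right)=O(m+qW+\lambda\ell).\qquad∎$$

## 6. Stage 2: giving the forks distinct colors

**Lemma 12.** *Suppose the only objects are $f$ forks. In $O(m\log q+q)$ time, and without changing the set of blanks, one can obtain at least $f/4$ forks such that forks with the same center have distinct colors.*

*Proof.* Let $b=\lfloor\log q\rfloor$. The first $2^b$ colors and the last $2^b$ colors together cover the palette. Choose whichever of these two sets contains the colors of more forks, and cancel the forks whose colors lie outside it. This leaves $f'\ge f/2$ forks. Identify the chosen colors with the $b$-bit strings.

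We perform passes $i=1,\dots,b$. Pass $i$ changes only bit $i$ of any color. Two forks *$i$-collide* if they have the same center and their colors agree in the first $i$ bits. Let $\Pi_i$ be the number of $i$-collisions after pass $i$. A center has at most $q/2$ forks, so $\Pi_0\le f'q/4$. We will ensure that $\Pi_i\le\Pi_{i-1}/2$.

*An auxiliary multigraph.* In pass $i$, let $\bar c$ denote $c$ with bit $i$ toggled. Put two held holes in the same *group* if their forks have the same center and the same color. Every group has even size.

Define a multigraph $\Gamma$ whose nodes are the groups and one extra node $*$. Its edges are the $c\bar c$-path components, over all color pairs $\{c,\bar c\}$, that have at least one held end hole. Each end of such an edge is attached to the group of the corresponding end hole, or to $*$ if that hole is free.

Every group has even degree, and therefore so does $*$. Decompose the edges of $\Gamma$ into cycles with no repeated node, allowing loops and cycles of length two.

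*Re-forming the forks.* A cycle through a group uses exactly two of the group's holes. Make the two corresponding blanks a fork. Doing this for all cycles re-forms all the forks, and it preserves the number of forks with each center and color. Each fork now belongs to one cycle.

To *toggle* a cycle, flip all its paths and replace each of its held end holes $(v,c)$ by $(v,\bar c)$. For a path with no edges, the two end holes simply exchange roles. Toggling changes bit $i$ in the colors of exactly the forks of that cycle, and it preserves (I1). Different cycles can be toggled independently.

*Choosing which cycles to toggle.* A cycle visits $*$ at most once, so all its groups have colors in a single set $\{c,\bar c\}$. It also visits each group at most once. Thus two forks of the same cycle with the same center have colors $c$ and $\bar c$. They do not $i$-collide, whether or not the cycle is toggled.

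Now process the cycles in order. Toggle a cycle exactly when this gives fewer $i$-collisions with the forks of earlier cycles. Each $(i-1)$-collision between the current cycle and an earlier one is an $i$-collision under exactly one of the two choices. Therefore $\Pi_i\le\Pi_{i-1}/2$.

The paths used in a pass are edge-disjoint, and the cycle decomposition takes linear time. The choices can be made with counters indexed by center and $i$-bit prefix. So each pass takes $O(m)$ time.

Since $2^b>q/2$, we finish with $\Pi_b\le f'/2$. Cancel one fork from each remaining collision. At least $f'/2\ge f/4$ forks remain. ∎

## 7. Stage 3: using the forks

**Lemma 13.** *Suppose the only objects are $f\ge1$ forks, and forks with the same center have distinct colors. In $O(m+f(q+\ell))$ time and with $O(q/k)$ flushes, one can obtain at least $f/6$ eliminations.*

*Proof.* While at least $f/2$ forks remain, perform the following round.

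For each center $x$ of a fork, take the colors of $k$ free holes at $x$ (Lemma 6(1)), and call this set $B_x$. For $t\in\mathbb Z_q$, say that $t$ *selects* a fork with center $x$ and color $c$ if $t-c\in B_x$, with arithmetic modulo $q$.

Each fork is selected by exactly $k$ values of $t$. By counting, in $O(fk+q)$ time, find a $t$ that selects at least $fk/(2q)$ forks. Let each selected fork also hold the hole $(x,t-c)$. These holes are distinct, because forks with the same center have distinct colors.

Go through the selected forks, skipping those that have been cancelled. For a fork $xv,xv'$ of color $c$, put $\beta=t-c$, cancel the fork, and proceed as follows.

- If $\beta=c$, color $xv$ with $c$.
- Otherwise, the $\beta c$-component of $x$ cannot contain all three holes $(x,\beta)$, $(v,c)$ and $(v',c)$. So one of the two blanks is unblocked. Launch it.

The sets $\{c,t-c\}$ are pairwise equal or disjoint, so (I3) holds and Lemma 7 applies. End the round with a flush.

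Let $E$ be the number of eliminations before the flush, and let $T$ be the number of tracks at the flush. Each elimination cancels at most one other fork or track. So at most $2E+T$ forks are lost before the flush. The flush causes $E'\ge T/2$ eliminations and loses at most $E'$ further forks. Thus the round loses at most $3(E+E')$ forks, which is three times its number of eliminations.

More than $f/2$ forks are lost over all rounds, so there are at least $f/6$ eliminations.

Every selected fork is lost in its round. So the number of rounds is at most $\min\{f,\ q/k+1\}$, and each fork is selected at most once. Selection costs $O(fq)$ in total. Launching and flushing cost $O(m+f\ell)$. ∎

**Proof of Lemma 3.** Apply Lemma 9. If it gives $\lambda/16$ eliminations, stop. Otherwise it gives at least $\lambda/8$ forks. Lemma 12 turns these into at least $\lambda/32$ forks with distinct colors at each center. Lemma 13 then gives at least $\lambda/192$ eliminations.

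Every surviving blank has its center in $S$. Vertices are deleted only in the $O(q/k)$ flushes, so Lemma 8 gives $\operatorname{vol}_G(X)=O(qm/(k\ell))$. Since $\lambda\le W$, the three running times sum to $O(m\log q+qW+\lambda\ell)$. ∎

This completes the proof of Theorem 1.
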